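\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,hyperref}
\numberwithin{equation}{section}
\newtheoremstyle{num}{5pt}{5pt}{\itshape}{}{\bfseries}{.}{0.5em}{\thmnumber{#2 -- }\thmname{#1}}
\theoremstyle{num}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{asmp}{Assumption (SG)}
\newenvironment{Dem}[1][]{\par\smallskip\noindent\emph{Proof#1 --} }{\hfill$\rhd$\par\medskip}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}\newcommand{\cC}{\mathcal C}
\newcommand{\bk}{{\bf k}}\newcommand{\bn}{{\bf n}}\newcommand{\one}{{\bf 1}}
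\newcommand{\sU}{\mathsf U}\newcommand{\sW}{\mathsf W}\newcommand{\sY}{\mathsf Y}
\newcommand{\eps}{\varepsilon}\newcommand{\bPi}{\boldsymbol\Pi}
\newcommand{\osc}{\operatorname{osc}}

\title{Local counterterms and global solutions for quasilinear singular SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We renormalize quasilinear parabolic systems of generalized (KPZ) type in any space
dimension, with counterterms that are explicit local functions of the solution. The
only probabilistic hypothesis is a spectral gap inequality for the noise. The result
covers the full subcritical regime in dimension $d\ge2$, and the range $\alpha_0>1/4$
allowed by the variance in dimension one. For scalar equations with bounded
coefficients, and for some with linearly growing noise coefficient, we prove that the
solutions never blow up.
\end{abstract}

\maketitle
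\tableofcontents

\section{Introduction}

Let $\T^d$ be the torus of dimension $d\ge1$. This work is about the quasilinear
generalized (KPZ) system
\begin{equation}\label{eq:main}
\big(\partial_t-a^{ij}(u)\partial_{ij}\big)u=f(u)\xi+g^{ij}(u)(\partial_iu,\partial_ju)
\end{equation}
on $\R_+\times\T^d$, with a H\"older continuous initial condition $u_0$. The unknown
takes values in $\R^N$, the noise $\xi$ in $\R^m$, and repeated indices $i,j$ are
summed from $1$ to $d$. The linear map $f(u)$, the bilinear maps $g^{ij}(u)$ and the
matrices $a^{ij}(u)$ are smooth functions of $u$. The system is parabolic in the sense
of Petrovskii, meaning that $a$ takes values in the open set
\[
\Lambda=\big\{(\lambda^{ij})\in(\R^{N\times N})^{d\times d}\ ;\
\text{the eigenvalues of $\lambda^{ij}\omega_i\omega_j$ have positive real part for }
\omega\in\R^d\setminus\{0\}\big\}.
\]
The noise has parabolic regularity just below $\alpha_0-2$, with $0<\alpha_0\le1$. One
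cannot expect $u$ to be better than $\alpha_0$-H\"older, so none of the three products
in \eqref{eq:main} is classically defined. One therefore mollifies the noise and asks
three questions. Do the solutions converge once a counterterm is added? Is this
counterterm a local function of the solution? Does the limit exist for all times?

For semilinear equations the subject starts with Hairer \cite{Hai14} and Gubinelli,
Imkeller \& Perkowski \cite{GIP}, and the first two questions are settled in
\cite{BHZ,CH,BCCH,HS}. The third one was answered recently in the full subcritical
regime, by Esquivel \& Schwarzfischer \cite{ES} for the generalized (PAM) equation and
by Sauer \& Steele \cite{SS} for the scalar one dimensional generalized (KPZ) equation
with a symmetric noise.

Quasilinear equations were first solved for $\alpha_0>2/3$ in \cite{OW,FG,BDH}.
Gerencs\'er \& Hairer \cite{GH} then built a general solution theory, in which the
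counterterms are a priori nonlocal. Locality was obtained for the one dimensional
spacetime white noise by Gerencs\'er \cite{Ger} and by Bruned, Gerencs\'er \& Nadeem
\cite{BGN}. The latter use renormalization constants that respect the chain rule, and
they get global solutions for this noise from It\^o calculus. Bruned \& Dotsenko
\cite{BD} extended the local result to rougher noises and to several components
sharing a scalar diffusion coefficient, still with $d=1$. For additive noise, a priori
bounds and stochastic estimates are proved in \cite{OSSW} and \cite{LOTT}.

Our starting point is the work \cite{BHK} of Bailleul, Hoshino \& Kusuoka on the case
$d=N=1$. Their Theorem 1 gives convergence up to a small random time, provided the
BPHZ models of a variable coefficient operator converge. They conjecture that this
holds for $\alpha_0>1/4$. Their Theorem 2 makes the counterterm a local function of the
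solution, up to a bounded error and under a second hypothesis. Broux, Singh \& Steele
\cite{BSS} have since constructed models for variable coefficient operators, and they
point out that their theorem does not directly give the first hypothesis. We do not
prove these two hypotheses. We reach the conclusions without them.

\medskip

We use Levi's classical parametrix \cite[Chapter 9]{Fri}, applied to the nonlinear
equation itself. Let $P^\lambda$ be the fundamental solution of
$\partial_t-\lambda^{ij}\partial_{ij}$. Leaving aside the initial condition, the ansatz
$u(z)=\int P^{a(u(y))}(z-y)w(y)\,dy$ turns \eqref{eq:main} into
\begin{equation}\label{eq:levi}
w(z)=\big(f(u)\xi+g^{ij}(u)(\partial_iu,\partial_ju)\big)(z)
+\int\big(a^{ij}(u(z))-a^{ij}(u(y))\big)\,\partial_{ij}P^{a(u(y))}(z-y)\,w(y)\,dy .
\end{equation}
Kernels that depend on a parameter go back to \cite{OW,GH}. In \cite{GH} the
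coefficient is frozen at the point $z$, whereas here it is frozen at the source point
$y$. The last term of \eqref{eq:levi} is then a commutator, which raises the degree. As
a consequence only finitely many shapes of trees are needed, and the counterterm is
local for every choice of renormalization constants.

Here is our hypothesis on the noise. The notations are gathered at the end of the
introduction.

\begin{asmp}
The noise $\xi$ is a centered stationary random distribution on $\R\times\T^d$ with
moments of all orders. There is a separable Hilbert space $\cH$ of distributions such
that
\begin{equation}\label{eq:SG}
\operatorname{Var}F\le\E\sup_{\|h\|_\cH\le1}|\partial_hF|^2
\end{equation}
for all $C^1$ cylindrical functions $F$ of $\xi$ whose gradient has polynomial growth.
Moreover there are $\alpha_0\in(0,1]$ and $\theta_0>2-2\alpha_0$ such that
\begin{equation}\label{eq:CM}
\fint_{B_R(z)}|h(\psi^r_y)|\,dy\lesssim\|h\|_\cH\;r^{\alpha_0-2}\,\big(1\wedge\tfrac rR\big)^{\theta_0}
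\end{equation}
uniformly in $h\in\cH$, $\psi\in\mathscr B$, $z\in\R^{1+d}$ and $r,R\in(0,2]$.
\end{asmp}

We check in Section \ref{sec:examples} that this holds for the spacetime white noise if
$d=1$ and for the space white noise if $d\in\{2,3\}$. It also holds for the fractional
spacetime noises of regularity $\alpha_0-2$, for \emph{every} $\alpha_0\in(0,1]$ if
$d\ge2$ and for $\alpha_0>1/4$ if $d=1$. Fix a mollifier $\rho$ and set
$\xi^\eps=\rho^\eps*\xi$ for $\eps\in(0,1]$.

\begin{thm}\label{thm:local}
Suppose that (SG) holds. There are a finite set of trees $\mathbb F$, smooth
deterministic functions $\lambda\mapsto\ell^\eps_\lambda(\tau)$ on $\Lambda$ that do not
depend on $a,f,g$, and polynomials $\mathfrak F[\tau](c,p)$ in $p$ and in the
derivatives of $a,f,g$ at $c$, of degree at most one in $p$, with the following
property. For $\eta\in(0,\alpha_0)$ and $u_0\in C^\eta(\T^d)$, let $u^\eps$ be the
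maximal classical solution of
\begin{equation}\label{eq:ren}
\big(\partial_t-a^{ij}(u^\eps)\partial_{ij}\big)u^\eps
=f(u^\eps)\xi^\eps+g^{ij}(u^\eps)(\partial_iu^\eps,\partial_ju^\eps)
+\sum_{\tau\in\mathbb F}\ell^\eps_{a(u^\eps)}(\tau)\,\mathfrak F[\tau](u^\eps,\nabla u^\eps)
\end{equation}
started from $u_0$. There are a random time $T_*\in(0,\infty]$ and a random function
$u$ on $[0,T_*)\times\T^d$, both independent of $\rho$, such that for every $T>0$, on
the event $\{T<T_*\}$,
\[
u^\eps\longrightarrow u\quad\text{in }\cC^\eta([0,T]\times\T^d),\text{ in probability.}
\]
If $T_*<\infty$ then $\|u(t)\|_{C^\eta}\to\infty$ as $t\uparrow T_*$.
\end{thm}

The convergence includes the fact that $u^\eps$ is defined on $[0,T]$, outside a part of
that event whose probability tends to zero. The numbers $\ell^\eps_\lambda(\tau)$ are
BPHZ constants built from $P^\lambda$ and its derivatives in $\lambda$. So
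\eqref{eq:ren} has the form found in Theorem 2 of \cite{BHK}, without error term. To our
knowledge, for $\alpha_0\le1/2$ no convergence result with local counterterms was
available in dimension $d\ge2$ or for systems with cross-diffusion. The second result
is new for $d=N=1$ as well. Set $\langle c\rangle=1+|c|$.

\begin{thm}\label{thm:global}
Suppose that (SG) holds, that $N=1$, that $a$ is uniformly elliptic, and that for some
$\mu\in[0,1]$ and all $n\ge0$
\begin{equation}\label{eq:growth}
|a^{(n)}(c)|+\langle c\rangle^{-\mu}|f^{(n)}(c)|+\langle c\rangle^{\mu}|g^{(n)}(c)|
\lesssim_n\langle c\rangle^{-n\mu}.
\end{equation}
Then every $u^\eps$ is global and $T_*=\infty$ almost surely. Moreover, for
$\alpha\in(0,\alpha_0)$ and $T,M>0$ there is an almost surely finite random variable $C$
such that
\begin{equation}\label{eq:apriori}
\sup_{0<t\le T}\Big(\|u(t)\|_\infty+t^{\alpha/2}[u(t)]_\alpha\Big)\le C
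\end{equation}
for all $u_0\in C^\eta(\T^d)$ with $\|u_0\|_\infty\le M$.
\end{thm}

The case $\mu=0$ is that of coefficients in $C_b^\infty$. The case $\mu=1$ allows
$f(u)=u$. Two restrictions in these statements cannot be removed. For $d=1$ and
fractional noise with $\alpha_0\le1/4$, the square of the gradient of the linear
solution has a diverging variance, which no counterterm of the above form cures
\cite{Hos,Hai24}. Theorem \ref{thm:global} fails for systems even when $f=0$, since the
harmonic map flow can blow up \cite{CD}.

Several ideas in the proofs are borrowed. The recursive definition of the renormalized
model is that of Bruned \cite{Bru}, and its use to identify the equation follows
Bailleul \& Bruned \cite{BB}. The stochastic estimates follow the spectral gap strategy
of Linares, Otto, Tempelmayr \& Tsatsoulis \cite{LOTT}, developed for trees by Hairer \&
Steele \cite{HS} and Bailleul \& Hoshino \cite{BH}. We give a complete proof because our
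trees have edges that do not regularize. Measuring the derivative with respect to the
noise in a Morrey norm keeps it short. The sup norm bound in Theorem \ref{thm:global}
comes from the comparison argument of \cite{ES}, also used in \cite{SS}. To pass from
there to a H\"older bound we prove a scale invariant local theory, which transfers to
\eqref{eq:ren} the Krylov--Safonov estimate of the equation without noise.

\medskip

\noindent\textbf{\emph{Organization of the work} --} Section \ref{sec:setting} introduces
kernels, trees and models. Section \ref{sec:local} solves the modelled form of
\eqref{eq:levi}. Section \ref{sec:ren} identifies the renormalized equation, shows that
the models converge and proves Theorem \ref{thm:local}. Theorem \ref{thm:global} is
proved in Section \ref{sec:global}. Three elementary lemmas are deferred to the
appendix.

\medskip

\noindent\textbf{\emph{Notations} --} \emph{Functions on $\R\times\T^d$ are seen as
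periodic functions on $\R^{1+d}$. For $z=(t,x)$ we set $\|z\|=|t|^{1/2}+|x|$, with
balls $B_r(z)$, and $|\bk|=2k_0+k_1+\dots+k_d$ for a multiindex $\bk$. We set
$\psi^r(t,x)=r^{-d-2}\psi(t/r^2,x/r)$ and $\psi^r_z=\psi^r(\cdot-z)$. The set
$\mathscr B$ consists of the functions supported in $B_1(0)$ with $C^2$ norm at most
one, and
\[
[F]_{z,r}=\sup_{\psi\in\mathscr B}|F(\psi^r_z)|.
\]
A mollifier is a smooth function supported in $B_1(0)$ with integral one. We write
$\mathsf T_z^{<\beta}F$ for the Taylor polynomial of $F$ at $z$ made of the terms with
$|\bk|<\beta$. The parabolic H\"older spaces are denoted by $\cC^\beta$, and
$[\,\cdot\,]_\eta$ is the H\"older seminorm, in space or in spacetime according to the
argument. A classical solution on $[s,s']$ is a H\"older continuous solution, of class
$C^{1,2}$ for $t>s$, such that
$(t-s)^{1/2}|\nabla u|+(t-s)|\nabla^2u|\lesssim(t-s)^\kappa$ for some $\kappa>0$. Such
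solutions are unique by Lemma \ref{lem:unique}.}

\section{The setting}\label{sec:setting}

We fix an irrational $\alpha\in(\eta,\alpha_0)$, so close to $\alpha_0$ that
$\theta_0>2-2\alpha$ and that $[\alpha,\alpha_0)$ contains no number $2/n$. The last
condition makes the set of trees of negative degree, and hence \eqref{eq:ren},
independent of $\alpha$. We also fix an integer $n_*>3/\alpha+3$.

\subsection{Kernels}

Let $\mathscr K$ be the space of kernels $P(t,x)=\one_{t>0}\,t^{-d/2}p(x/\sqrt t)$, with
$p$ in the Schwartz space, whose topology it inherits. Fix $\chi\in C_c^\infty(B_1(0))$
equal to one near the origin, and functions
$\chi_\bk\in C^\infty_c(B_1(0)\cap\{t>0\})$ with $\int z^\bn\chi_\bk=\one_{\bn=\bk}$ for
$|\bn|,|\bk|\le3$. The kernel
\[
K=K^P=\chi P-\sum_{|\bk|\le3}\chi_\bk\int z^\bk\chi(z)P(z)\,dz
\]
is linear in $P$ and annihilates the polynomials of degree at most $3$. The function
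$K_{(0)}(t,x)=K(t,x)-2^dK(4t,2x)$ is smooth and supported in $B_1(0)$, and
\begin{equation}\label{eq:dyadic}
K=\sum_{j\ge0}K_{(j)},\qquad K_{(j)}(t,x)=2^{jd}K_{(0)}(4^jt,2^jx).
\end{equation}
So $K$ satisfies Assumptions 5.1 and 5.4 of \cite{Hai14}. The remainder $P-K$ is smooth,
vanishes for $t\le0$ and decays rapidly in $x$, locally uniformly in $t$. All these
properties hold uniformly on the bounded subsets of $\mathscr K$.

\begin{lem}\label{lem:sep}
Let $\Lambda_0\subset\Lambda$ be compact. There are kernels $P_k\in\mathscr K$ and
smooth $\R^{N\times N}$-valued functions $\phi_k$, $k\ge1$, such that $(k^2P_k)_k$ is
bounded in $\mathscr K$, the sum $\sum_k\|\phi_k\|_{C_b^{n_*}}$ is finite, and
$P^\lambda=\sum_k\phi_k(\lambda)P_k$ for $\lambda$ in a neighbourhood of $\Lambda_0$.
\end{lem}

\begin{Dem}
The profile of $P^\lambda$ has Fourier transform $\exp(-\lambda^{ij}\omega_i\omega_j)$,
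so $\lambda\mapsto P^\lambda$ is smooth from $\Lambda$ to $\mathscr K^{N\times N}$.
Multiply it by a cutoff equal to one near $\Lambda_0$ and expand each entry in a real
Fourier series on a large cube. Enumerate the terms by increasing frequency. The $k$-th
coefficient decays faster than any power of $k$ in every seminorm of $\mathscr K$, and
the $C^{n_*}$ norm of the $k$-th mode grows polynomially. It remains to move a large
power of $k$ from the mode to the coefficient.
\end{Dem}

\subsection{The regularity structure}

\begin{defn}
A \textbf{tree} is a finite rooted non-planar tree with the following decorations. Each
node $v$ carries a multiindex $\bk_v$, and possibly a noise label $(l,\varrho)$ with
$1\le l\le m$ and $\varrho\in C_c^\infty(B_1(0))$. Each edge $e$ carries a multiindex
$\bn_e$ and a kernel label $P\in\mathscr K$. The \textbf{load} of a node is the sum of
the $|\bn_e|$ over the edges to its children, plus $2$ if it carries a noise. We require
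that all loads be at most $2$ and that every childless node other than the root carry a
noise.
\end{defn}

As usual we write $\tau=X^\bk\zeta\prod_b\I_{\bn_b}^{P_b}(\sigma_b)$, where $\zeta$ is
$\one$ or a noise $\Xi$, and we set $\I^P_\bn(X^\bk)=0$. The $\sigma_b$ are the branches
of $\tau$, and a tree $\I_\bn^P(\sigma)$ is called planted. The abstract derivative
$D^\bn$ acts on polynomials in the usual way and adds $\bn$ to the root edge of a
planted tree. Degrees are given by $|X^\bk|=|\bk|$, $|\Xi|=\alpha-2$ and
$|\I_\bn^P\sigma|=|\sigma|+2-|\bn|$, and add up in products. If $\tau$ has $\nu(\tau)$
noises then
\begin{equation}\label{eq:degree}
|\tau|=\nu(\tau)\alpha-2+\mathfrak d(\tau),\qquad
\mathfrak d(\tau)=\sum_v\big(2-\operatorname{load}(v)+|\bk_v|\big)\in\mathbb N .
\end{equation}
In particular $|\tau|\ge\alpha-2$, the branches of $\tau$ have degree at most $|\tau|$,
and only polynomials have an integer degree.

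\begin{defn}
Let $w\in\R^{1+d}$, and let a polynomial $Q(P,\sigma)$ be given for each kernel $P$ and
each non-polynomial tree $\sigma$. The associated \textbf{substitution} is the linear
and multiplicative map $\Gamma$ such that
\[
\Gamma X^\bk=(X+w)^\bk,\qquad\Gamma\Xi=\Xi,\qquad
\Gamma\I^P_\bn\sigma=\I^P_\bn\Gamma\sigma+D^\bn Q(P,\sigma).
\]
\end{defn}

Write $\sigma\prec\tau$ if $\sigma$ has fewer edges than $\tau$, or as many edges and a
smaller sum $\sum_v|\bk_v|$. Then $\Gamma\tau-\tau$ is a combination of trees
$\sigma\prec\tau$. We sometimes allow the $Q(P,\sigma)$ to be formal power series.

A node is \emph{bare} if it has no noise, $\bk_v=0$, and it has exactly one child, joined
by an edge with $|\bn_e|=2$. A tree is \emph{reduced} if no two bare nodes are adjacent.
A node that is not bare carries a noise, or has at least two children, or contributes to
$\mathfrak d(\tau)$. So a tree has at most $2\nu(\tau)+\mathfrak d(\tau)$ such nodes. By
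\eqref{eq:degree} the reduced trees of degree at most $0$ have at most $E_0$ edges, for
some $E_0$ depending only on $\alpha$.

Fix a compact set $\Lambda_0\subset\Lambda$ and an integer $E$. Our regularity structure
is spanned by the trees of degree less than $3$, with at most $E$ edges, with kernel
labels among the $P_k$ of Lemma \ref{lem:sep}, and with noise labels $(l,\rho^\eps)$. We
write $\I^k$ for $\I^{P_k}$ and $\Xi=(\Xi_l)_l$ for the noises, so that the structure
does not depend on $\eps$. Each homogeneous component is completed for the $\ell^1$ norm
$|\cdot|_\beta$ of the coefficients. The structure group consists of the bounded
substitutions for which $\Gamma-\mathrm{id}$ lowers the degree.

Let $\mathscr W$ be the sector spanned by the trees of degree at most $0$ with at most
$E_0$ edges. Let $\mathscr U$ be the function-like sector spanned by the products of
polynomials and of trees $\I^k\sigma$ with $\sigma\in\mathscr W$. We take $E$ so large
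that the finitely many products and integrations performed below on these two sectors
create no tree of degree less than $3$ with more than $E$ edges. Finally we fix
$\gamma\in(0,\alpha)$ smaller than every positive degree.

\subsection{Models and modelled distributions}

Let $\ell$ be a linear form on trees that vanishes on noises, on planted trees and on
trees of nonnegative degree. Set $\xi_\one=1$, and $\xi_\Xi=\varrho*\xi_l$ if $\Xi$ has
label $(l,\varrho)$.

\begin{defn}
A \textbf{realization} with centre $z$ is a linear map $\Pi$ from trees to smooth
functions such that $\Pi\I^P\sigma-K^P*\Pi\sigma$ is always a polynomial, and such that
for $\tau=X^\bk\zeta\prod_b\I^{P_b}_{\bn_b}\sigma_b$ one has
\begin{equation}\label{eq:real}
\Pi\tau(y)=\Pi^\times\tau(y)+\ell\big(\Theta^\Pi_y\tau\big),\qquad
\Pi^\times\tau(y)=(y-z)^\bk\,\xi_\zeta(y)\prod_b\partial^{\bn_b}\big(\Pi\I^{P_b}\sigma_b\big)(y).
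\end{equation}
Here $\Theta^\Pi_y$ is the substitution with $w=y-z$ whose $Q(P,\sigma)$ is the Taylor
series of $\Pi\I^P\sigma$ at $y$.
\end{defn}

Only finitely many terms of $\Theta_y^\Pi\tau$ have negative degree, so \eqref{eq:real}
makes sense. It is a way of writing the recursion of \cite{Bru}. The last term vanishes
on polynomials, noises and planted trees. By induction on the number of edges, a
realization is determined by its centre and by the polynomials
$\Pi\I^P\sigma-K^P*\Pi\sigma$ for non-polynomial $\sigma$, and these can be prescribed
freely. We often drop the label $P$.

\begin{lem}\label{lem:real}
If $\Pi$ is a realization and $\Gamma$ a substitution, then $\Pi\Gamma$ is a
realization. Two realizations $\Pi,\Pi'$ satisfy $\Pi'=\Pi\Gamma$ for a unique
substitution, whose polynomials are given by
\begin{equation}\label{eq:Q}
\Pi\,Q(P,\sigma)=\Pi'\I^P\sigma-\Pi\I^P\Gamma\sigma .
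\end{equation}
\end{lem}

\begin{Dem}
The function $\Pi\Gamma\I\sigma=\Pi\I\Gamma\sigma+\Pi Q$ differs from
$K*\Pi\Gamma\sigma$ by a polynomial. The maps $(\Pi\Gamma)^\times$ and $\Pi^\times\Gamma$
are multiplicative and agree on $X$, on noises and on planted trees, so they are equal.
Writing $J_y$ for the Taylor series at $y$, we have
\[
\Theta_y^\Pi\Gamma\I_\bn\sigma=\I_\bn\Theta^\Pi_y\Gamma\sigma+D^\bn J_y(\Pi\I\Gamma\sigma+\Pi Q)
=\I_\bn\Theta^\Pi_y\Gamma\sigma+D^\bn J_y(\Pi\Gamma\I\sigma).
\]
Hence $\Theta^\Pi_y\Gamma=\Theta_y^{\Pi\Gamma}$, and $\Pi\Gamma$ satisfies \eqref{eq:real}.
For the second claim, $w$ is the difference of the centres. If $\Pi'\sigma=\Pi\Gamma\sigma$
then the right hand side of \eqref{eq:Q} is a polynomial, and \eqref{eq:Q} is equivalent
to $\Pi'\I\sigma=\Pi\Gamma\I\sigma$. This defines $\Gamma$ by induction.
\end{Dem}

Let $\bPi$ and $\Pi_z$ be the realizations with centres $0$ and $z$ such that, for
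non-polynomial $\sigma$,
\[
\bPi\I\sigma=K*\bPi\sigma,\qquad
\Pi_z\I\sigma=K*\Pi_z\sigma-\mathsf T_z^{<|\sigma|+2}(K*\Pi_z\sigma).
\]
Define $\Gamma_{yz}$ by $\Pi_z=\Pi_y\Gamma_{yz}$. By \eqref{eq:Q} and induction its
polynomials $Q(P,\sigma)$ have degree less than $|\sigma|+2$, so
$\Gamma_{yz}-\mathrm{id}$ lowers the degree. Set $\Theta_z=\Theta_z^{\Pi_z}$. The Taylor
series of $\Pi_z\I\sigma$ at $z$ has only terms of degree larger than $|\sigma|+2$.
Therefore
\begin{equation}\label{eq:vanish}
\Theta_z\text{ does not lower degrees},\qquad
\Pi_z^\times\tau(z)=\Pi_z\tau(z)=0\quad\text{if }|\tau|>0 .
\end{equation}

\begin{lem}\label{lem:bphz}
There is a unique $\ell$, the \textbf{BPHZ character}, such that $\E\,\bPi\tau(y)=0$ for
all $y$ and all $\tau$ of negative degree. For this choice $\ell(\tau)$, $\Pi_z\tau$ and
the polynomials of $\Gamma_{yz}$ are continuous multilinear functions of the kernels $P$
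and the functions $\varrho$ that label the tree.
\end{lem}

\begin{Dem}
We argue by induction on the number of edges. If $\tau$ is a noise or is planted, then
$\E\,\bPi\tau=0$ because $\xi$ is centered or by the induction hypothesis. Otherwise
$\Theta_0^{\bPi}\tau-\tau$ only contains trees with fewer edges, so the condition
$\E\,\bPi\tau(0)=0$ determines $\ell(\tau)$. Let $S_y$ be the substitution with $w=y$ and
$Q=0$. The translate by $y$ of $\bPi$ is the realization $\bPi S_y$ of the translated
noise, since they have the same centre and polynomials. So $\bPi\tau(y)$ has the law of
$\bPi(S_y\tau)(0)$, which is centered. Finally each label occurs exactly once in each
term of these recursions, and all derivatives can be put on the smooth noises.
\end{Dem}

From now on $\ell$ is the BPHZ character, and $Z^\eps=(\Pi_z,\Gamma_{yz})$ is the
restriction of these maps to our structure. Theorem \ref{thm:model} below, whose proof
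does not use Section \ref{sec:local}, shows that $Z^\eps$ is a model in the sense of
\cite{Hai14}. We only use models of this form. Given a horizon $T_0$, we write $\|Z\|$
and $\|Z;\bar Z\|$ for their usual norm and distance on $[-5,T_0+5]\times\T^d$.

For $T\le1$ and a function $F$ on $(0,T]\times\T^d$ with components of degree
$\beta<\gamma'$, set
\[
\|F\|_{\gamma',\eta'}=\sup_{z,\beta}\,t^{\frac{\beta-\eta'}2}|F(z)|_\beta
+\sup_{z,z',\beta}\,(t\wedge t')^{\frac{\gamma'-\eta'}2}
\frac{|F(z')-\Gamma_{z'z}F(z)|_\beta}{\|z'-z\|^{\gamma'-\beta}},
\]
where $\|z'-z\|^2\le t\wedge t'$ in the second supremum. This is the norm of
\cite[Section 6]{Hai14} when $\eta'$ is at most the regularity of the sector. Note that
$\|F\|_{\gamma',\eta'-\eta}\le T^{\eta/2}\|F\|_{\gamma',\eta'}$. The distance
$\|F;\bar F\|$ for two models is defined in the usual way. We identify smooth functions
with their Taylor lifts and truncate every expression at the order of the norm in use.
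We rely on the following results: Propositions 6.9, 6.12, 6.13, 6.15, 6.16 and Lemma 7.3
of \cite{Hai14}, and \cite[Proposition 3.11]{HP} for (b) with two models.

\begin{prop}\label{prop:hairer}
The following holds uniformly in $T\le1$, in $k$, and over models of bounded norm.
\begin{enumerate}
\item[(a)] If $F_1,F_2$ take values in sectors of regularities $\beta_1\ge\eta_1$ and
$\beta_2\ge\eta_2$, and $\gamma'\le(\gamma_1+\beta_2)\wedge(\gamma_2+\beta_1)$, then
$\|F_1F_2\|_{\gamma',\eta_1+\eta_2}\lesssim\|F_1\|_{\gamma_1,\eta_1}\|F_2\|_{\gamma_2,\eta_2}$.
Moreover $\|D_iF\|_{\gamma'-1,\eta'-1}\lesssim\|F\|_{\gamma',\eta'}$.
\item[(b)] For $\mathscr U$-valued $U$ with $\|U\|_{\gamma+2,0}$ bounded, one has
$\|\Phi(U)\|_{\gamma+2,0}\lesssim\|\Phi\|_{C_b^{n_*}}$.
\item[(c)] Let $Y$ vanish for $t\ge T/2$, and extend it by zero to all times. Its
reconstruction satisfies $\|\cR Y\|_{\cC^{\eta-2}}\lesssim\|Y\|_{\gamma,\eta-2}$. There is
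a linear operator $\cP_k$ such that $\cP_kY-\I^kY$ takes polynomial values,
$\cR\cP_kY=P_k*\cR Y$, and $\|\cP_kY\|_{\gamma+2,\eta}\lesssim\|Y\|_{\gamma,\eta-2}$.
\item[(d)] These operations are Lipschitz on bounded sets, jointly in their arguments
and in the model.
\end{enumerate}
\end{prop}

In (c), our norm requires the $\one$-component $P_k*\cR Y$ of $\cP_kY$ to be
$O(t^{\eta/2})$. This holds because that function is $\eta$-H\"older and vanishes for
$t\le0$. By homogeneity, the bounds (d) for linear and bilinear operations have the
Leibniz form. For instance, if $r_b$ bounds the norms of $F_b$ and $\bar F_b$, then
\[
\|F_1F_2;\bar F_1\bar F_2\|\lesssim r_2\|F_1;\bar F_1\|+r_1\|F_2;\bar F_2\|+r_1r_2\|Z;\bar Z\|.
\]
Since our models are smooth, $\cR F(z)=\big(\Pi_zF(z)\big)(z)$ for $t>0$ whenever $F$ has
positive order. One has $\cR D_iF=\partial_i\cR F$ whenever $F$ has order larger than one.

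\section{Local well-posedness}\label{sec:local}

In this section and in Sections \ref{sec:coh} and \ref{sec:req} we assume that
$a,f,g\in C_b^\infty$ and that $a$ takes values in $\Lambda_0$. Set
$\Phi_k=\phi_k\circ a$, and let $V_0$ be the lift of $v_0=e^{t\Delta}u_0$. Let
$\chi_T(t)=\chi_1(t/T)$ be a smooth cutoff equal to $1$ for $t\le T/3$ and to $0$ for
$t\ge T/2$. The modelled form of \eqref{eq:levi} is the system
\begin{equation}\label{eq:fixed}
\left\{\begin{aligned}
V&=\sum_k\cP_kY_k,\qquad\text{where }U=V_0+V\text{ and }Y_k=\chi_T\,\Phi_k(U)W,\\
W&=f(U)\Xi+g^{ij}(U)(D_iU,D_jU)+\big(a^{ij}(U)-\delta^{ij}\big)D_{ij}V_0
+\sum_k\big[a^{ij}(U),D_{ij}\cP_k\big]Y_k,
\end{aligned}\right.
\end{equation}
with $[B,D_{ij}\cP_k]Y=B\,D_{ij}\cP_kY-D_{ij}\cP_k(BY)$.

We first show that the commutator is small when $B$ oscillates little at a scale much
larger than $\sqrt T$. Let $L\ge1$ be such that $R=L\sqrt T\le1/10$. For $x_0\in\T^d$ let
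$\zeta(x)$ be a smooth cutoff at scale $R$, equal to $1$ for $|x-x_0|\le2R$ and to $0$ for
$|x-x_0|\ge3R$. Let $b$ be the $\one$-component of $B(T,x_0)$. Note that
$\|\zeta\|_{\gamma+2,0}+\|\chi_T\|_{\gamma+2,0}\lesssim1$. We set
\[
\osc_L(B)=\sup_{x_0}\|\zeta\,(B-b)\|_{\gamma+2,0}.
\]

\begin{lem}\label{lem:comm}
Let $B,\bar B$ be $\mathscr U$-valued with bounded $\|\cdot\|_{\gamma+2,0}$ norms, for two
models $Z,\bar Z$ of bounded norm. Let $Y,\bar Y$ vanish for $t\ge T/2$ and have
$\|\cdot\|_{\gamma,\eta-2}$ norms at most $r$. Then, uniformly in $k,T,L$,
\begin{align*}
\big\|[B,D_{ij}\cP_k]Y;[\bar B,D_{ij}\bar\cP_k]\bar Y\big\|_{\gamma,\eta-2}
\lesssim{}&\big(\osc_L(B)+\osc_L(\bar B)+L^{\eta-2}\big)\|Y;\bar Y\|_{\gamma,\eta-2}\\
&+r\big(\|B;\bar B\|_{\gamma+2,0}+\|Z;\bar Z\|\big).
\end{align*}
\end{lem}

\begin{Dem}
The norm only compares points at distance at most $\sqrt T\le R$, so it suffices to bound
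it on each region $\{|x-x_0|\le R\}$. Constants commute with $D_{ij}\cP_k$. On that region
we thus have
\[
[B,D_{ij}\cP_k]Y=[\zeta(B-b),D_{ij}\cP_k]Y-D_{ij}\cP_kY',\qquad Y'=(1-\zeta)(B-b)Y .
\]
Each of the two products that make up the first term obeys the claimed bound, by
Proposition \ref{prop:hairer}. The function $Y'$ vanishes for $|x-x_0|\le2R$. On our
region $D_{ij}\cP_kY'$ is therefore a multiple of $\one$, equal to its reconstruction
$\partial_{ij}P_k*\cR Y'$. The terms of \eqref{eq:dyadic} with $2^{-j}\le R$ do not
contribute to it. Summing the other terms gives
\[
|\partial^\bn P_k*\cR Y'|\lesssim R^{\eta-|\bn|}\,\|\cR Y'\|_{\cC^{\eta-2}},\qquad2\le|\bn|\le4 .
\]
Hence the $\|\cdot\|_{\gamma,\eta-2}$ norm of $D_{ij}\cP_kY'$ on the region is at most a
constant times $(\sqrt T/R)^{2-\eta}\|\cR Y'\|_{\cC^{\eta-2}}$, and $\sqrt T/R=1/L$. The
same computation applies to the difference $\cR Y'-\bar\cR\bar Y'$, which is estimated by
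Proposition \ref{prop:hairer}.
\end{Dem}

For $A\ge1$ set $\|v\|_A=A\|v\|_\infty+[v]_\eta$. The powers of $A$ in the next statement
are those dictated by scaling, and this is what Section \ref{sec:global} needs.

\begin{thm}\label{thm:fixed}
For $M\ge1$ there are $c,C>0$ with the following property. They depend on the
coefficients only through a bound on their $C_b^{n_*}$ norms. Let $A\ge1$ and
\[
T_A=cA^{-2/\eta},\qquad T=3T_A .
\]
If $\|Z\|\le M$, $\|u_0\|_\infty\le M$ and $[u_0]_\eta\le A$, then \eqref{eq:fixed} has a
solution on $(0,T]$ such that $u=\cR U$ satisfies
\begin{equation}\label{eq:bounds}
u(0)=u_0,\qquad[u]_\eta\le CA,\qquad[u(t)]_\alpha\le Ct^{-\alpha/2}.
\end{equation}
If $\bar u$ is obtained from data $(\bar Z,\bar u_0,\bar f)$ that obey the same bounds, with
the same $a$ and $g$, then on $[0,T]\times\T^d$
\begin{equation}\label{eq:stab}
\|u-\bar u\|_A\le C\epsilon,\qquad
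\epsilon=\|u_0-\bar u_0\|_A+A\|Z;\bar Z\|+\|f-\bar f\|_{C_b^{n_*}}.
\end{equation}
The same holds from any initial time in $[0,T_0]$.
\end{thm}

\begin{Dem}
Denote by $(V',W')$ the right hand side of \eqref{eq:fixed}. We work in the closed space of
pairs such that $W$ takes values in the span of the reduced trees of degree at most $0$,
and $V$ in the span of the polynomials and of the $\I^k\sigma$ with $\sigma$ reduced and of
negative degree.

This space is stable. Indeed, multiplying a tree by a tree of $\mathscr U$ other than
$\one$ gives a root that is not bare, so only the commutator needs a check. Write
$B=a^{ij}(U)$ as the sum of its $\one$-component and of a rest $\widetilde B$. The
$\one$-component cancels in $B\,\I^k_{ij}Y_k-\I^k_{ij}(BY_k)$, and what remains is
$\widetilde B\,\I^k_{ij}Y_k-\I_{ij}^k(\widetilde BY_k)$. In the first term the root is not
bare, and in the second its child is not bare. Both are reduced.

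Set $\delta=AT^{\eta/2}$. For constants $1\le C_1\le C_2$ with $C_2\delta\le1$, consider the
set
\[
\|W\|_{\gamma,\eta-2}\le C_1A,\qquad\|V\|_{\gamma+2,\eta}\le C_2A .
\]
The implicit constants below do not depend on $C_1,C_2,L,\delta,A$. Since
$|\partial^\bk v_0|\lesssim At^{(\eta-|\bk|)/2}$ for $\bk\ne0$, on this set we have
\[
\|U\|_{\gamma+2,0}\lesssim1,\quad\|D_iU\|_{\gamma+1,\eta-1}\lesssim C_2A,\quad
\|D_iU\|_{\gamma+1,-1}\lesssim C_2\delta,\quad\|D_{ij}V_0\|_{\gamma,\eta-2}\lesssim A .
\]
We also have $\|\Xi\|_{\gamma,\eta-2}\lesssim1$ and
$\sum_k\|Y_k\|_{\gamma,\eta-2}\lesssim\|W\|_{\gamma,\eta-2}$. On the region
$\{|x-x_0|\le4R\}$ the $\|\cdot\|_{\gamma+2,0}$ norm of $U-u_0(x_0)$ is
$O((L^\eta+C_2)\delta)$. Composition is a pointwise operation and is Lipschitz for this
norm, so $\osc_L(a^{ij}(U))\lesssim(L^\eta+C_2)\delta$. Set
$\kappa=(L^\eta+C_2)\delta+L^{\eta-2}$. Proposition \ref{prop:hairer}, and Lemma
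\ref{lem:comm} with $\bar Z=Z$, $\bar B=B$ and $\bar Y=0$, give
\[
\|V'\|_{\gamma+2,\eta}\le C_0C_1A,\qquad
\|W'\|_{\gamma,\eta-2}\le C_0\big(1+C_2^2\delta+\kappa C_1\big)A
\]
for some $C_0\ge1$.

Take now a second pair, for the second set of data, and write $\Delta_V$ and $\Delta_W$ for
the distances in the above norms. We have
$A\|U;\bar U\|_{\gamma+2,0}\lesssim\delta\Delta_V+\epsilon$ and
$\|D_iU;D_i\bar U\|_{\gamma+1,\eta-1}\lesssim\Delta_V+\epsilon$, hence
$\sum_k\|Y_k;\bar Y_k\|_{\gamma,\eta-2}\lesssim\Delta_W+C_1(\delta\Delta_V+\epsilon)$. When
$\kappa\le1$ the same two results give, after increasing $C_0$,
\[
\Delta_{V'}\le C_0\big(\Delta_W+C_1(\delta\Delta_V+\epsilon)\big),\qquad
\Delta_{W'}\le C_0\big(\kappa\Delta_W+C_2^2(\delta\Delta_V+\epsilon)\big).
\]
Choose $C_1=3C_0$ and $C_2=C_0C_1$. Then choose $L$ large and $\delta$ small, so that
$4C_0\kappa\le1$, $16C_0^2C_2^2\delta\le1$ and $L\delta^{1/\eta}\le1/10$. The last condition
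gives $R\le1/10$, and the choice of $\delta$ fixes $c$. The set is mapped to itself and
\[
\Delta_{V'}+4C_0\Delta_{W'}\le\tfrac12\big(\Delta_V+4C_0\Delta_W\big)+O(\epsilon).
\]
So there is a unique fixed point in the set, and $\Delta_V+\Delta_W\lesssim\epsilon$ for two
fixed points.

We have $u=v_0+\sum_kP_k*\cR Y_k$. The sum vanishes at $t=0$, and convolution with $P_k$
maps $\cC^{\eta-2}$ to $\cC^\eta$. This gives \eqref{eq:stab} and the bound on $[u]_\eta$.
The last bound in \eqref{eq:bounds} follows from $\|U\|_{\gamma+2,0}\lesssim1$, because $u$
is the $\one$-component of $U$ and all other components have degree at least $\alpha$.
\end{Dem}

\section{Renormalization matters}\label{sec:ren}

We identify the equation solved by $\cR U$ in Sections \ref{sec:coh} and \ref{sec:req}. The
probabilistic part is Section \ref{sec:bphz}. Set
\[
\cN(U)=a^{ij}(U)D_{ij}U+g^{ij}(U)(D_iU,D_jU)+f(U)\Xi .
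\]

\subsection{Coherence and counterterm}\label{sec:coh}

Write $\equiv_\beta$ for equality modulo terms of degree at least $\beta$. For $c\in\R^N$ and
$p\in(\R^N)^d$ consider the algebraic system
\begin{equation}\label{eq:alg}
\sU\equiv_2c\one+p_iX_i+\sum_k\I^k\sY_k,\qquad
\sW\equiv_0\cN(\sU)-\sum_k\I^k_{ij}\big(a^{ij}(\sU)\sY_k\big),\qquad\sY_k=\Phi_k(\sU)\sW .
\end{equation}

\begin{prop}\label{prop:alg}
The system \eqref{eq:alg} has a unique solution with $\sU$ of degree less than $2$ and
$\sW$ of negative degree. The function $\mathfrak C^\eps(c,p)=\ell(\cN(\sU))=\ell(\sW)$ has
the form
\[
\mathfrak C^\eps(c,p)=\sum_{\tau\in\mathbb F}\ell^\eps_{a(c)}(\tau)\,\mathfrak F[\tau](c,p)
\]
described in Theorem \ref{thm:local}, and this expression does not depend on $\Lambda_0$ or
on the expansion of Lemma \ref{lem:sep}.
\end{prop}

\begin{Dem}
Set $\lambda=a(c)$ and $\widetilde a=a(\sU)-\lambda\one$, whose terms have degree at least
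$\alpha$. Given the first relation, the second one reads
\[
\sW\equiv_0f(\sU)\Xi+g^{ij}(\sU)(D_i\sU,D_j\sU)
+\sum_k\Big(\widetilde a^{ij}\,\I^k_{ij}\sY_k-\I^k_{ij}(\widetilde a^{ij}\sY_k)\Big).
\]
Suppose that $\sW$ is known modulo degree $\beta$ and $\sU$ modulo degree $\beta+2$. This
formula determines $\sW$ modulo degree $\beta+\alpha$, and the first relation then
determines $\sU$ modulo degree $\beta+\alpha+2$. Starting from $\beta=\alpha-2$ we get
existence and uniqueness in finitely many steps.

Let $E_{ll'}$ be the elementary matrices. Insert in this recursion the Taylor formula
\[
\Phi_k(\sU)=\sum_{q,l,l'}\partial^q\phi_k^{ll'}(\lambda)\,\frac{\widetilde a^{\,q}}{q!}\,E_{ll'} .
\]
The index $k$ then only occurs in the combinations
$\sum_k\partial^q\phi_k^{ll'}(\lambda)\,\I^k$. Treat each combination as a single edge with
label $(q,l,l')$. The recursion now gives
$\sW=\sum_{\tau\in\mathbb F}\mathfrak F[\tau](c,p)\,\tau$, for a finite set $\mathbb F$ of
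trees with such labels, and with coefficients that are universal polynomials in $p$ and the
derivatives of $a,f,g$ at $c$. By Lemmas \ref{lem:sep} and \ref{lem:bphz}, the value of $\ell$
on $\tau$ is its value on the tree whose edges carry the kernels
$\partial_\lambda^q(P^\lambda)^{ll'}$. We call it $\ell^\eps_\lambda(\tau)$. It is defined
and smooth on all of $\Lambda$. Finally the recursion shows that $\mathfrak F[\tau]$ is
homogeneous in $p$ of degree $\mathfrak d(\tau)$, and $\mathfrak d(\tau)\le1$ by
\eqref{eq:degree}.
\end{Dem}

Uniqueness in \eqref{eq:alg} has two consequences that we use in Section \ref{sec:global}.
First, $\mathfrak C^\eps=0$ if $f=0$. Second, for $c_0\in\R^N$ and $b>0$, the function
$c_0+b\widetilde u$ solves \eqref{eq:ren} if and only if $\widetilde u$ solves
\eqref{eq:ren} for the coefficients
\begin{equation}\label{eq:affine}
a(c_0+b\,\cdot),\qquad b^{-1}f(c_0+b\,\cdot),\qquad b\,g(c_0+b\,\cdot).
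\end{equation}
Indeed $((\sU-c_0\one)/b,\sW/b)$ solves the corresponding algebraic system.

\subsection{Renormalized equation}\label{sec:req}

\begin{prop}\label{prop:equation}
For $Z=Z^\eps$, the function $u$ of Theorem \ref{thm:fixed} is a classical solution of
\eqref{eq:ren} on $[0,T_A]$.
\end{prop}

\begin{Dem}
The functions $\partial_iu=\cR D_iU$ and $\partial_{ij}u=\cR D_{ij}U$ are continuous for
$t>0$, and bounded by $\eps$-dependent multiples of $t^{(\eta-1)/2}$ and $t^{(\eta-2)/2}$. It
remains to compute $\partial_tu$. Lemma \ref{lem:sep} gives, for every $c\in\R^N$,
\[
\sum_k\big(\Phi_k(c)\,\partial_tP_k-a^{ij}(c)\Phi_k(c)\,\partial_{ij}P_k\big)=\delta_0\,\mathrm{Id},
\]
and this identity may be differentiated $n_*$ times in $c$. For a smooth function $\Phi$, the
value at $y$ of $\cR(\Phi(U)\chi_TW)$ is a linear combination of the derivatives of $\Phi$ at
$u(y)$, with coefficients that do not depend on $\Phi$ and are integrable in $y$. Apply this
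linear combination to the above identity translated by $y$, and integrate in $y$. We get, in
the sense of distributions,
\[
\sum_k\Big(\partial_tP_k*\cR Y_k-\partial_{ij}P_k*\cR\big(a^{ij}(U)Y_k\big)\Big)=\cR(\chi_TW).
\]
The second equation of \eqref{eq:fixed} can be written
\begin{equation}\label{eq:W}
W=\cN(U)-(\partial_tv_0)\one-\sum_kD_{ij}\cP_k\big(a^{ij}(U)Y_k\big).
\end{equation}
Combining the last two displays gives $\partial_tu=\cR\cN(U)$ for $0<t\le T_A$.

Fix such a point $z$. By \eqref{eq:real},
\[
\cR\cN(U)(z)=\Pi_z^\times\cN(U(z))(z)+\ell\big(\Theta_z\cN(U(z))\big).
\]
The map $\Pi_z^\times(\cdot)(z)$ is multiplicative and vanishes in positive degree. It sends
$U(z)$, $D_iU(z)$, $D_{ij}U(z)$ and $\Xi$ to the values at $z$ of $u$, $\partial_iu$,
$\partial_{ij}u$ and $\xi^\eps$. The first term is therefore the value at $z$ of
$a^{ij}(u)\partial_{ij}u+g^{ij}(u)(\partial_iu,\partial_ju)+f(u)\xi^\eps$.

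The map $\Theta_z$ is multiplicative, fixes $\Xi$, commutes with $D_i$, and commutes with
$\I^k_\bn$ up to polynomials. By \eqref{eq:vanish} it respects the relations
$\equiv_\beta$ and preserves the $\one$-component of $U(z)$, so it commutes with composition
by smooth functions. The polynomial part of $\Theta_zU(z)$ is the Taylor series of
$\Pi_zU(z)$ at $z$, which starts with $u(z)\one+\partial_iu(z)X_i$. Apply $\Theta_z$ to the
first equation of \eqref{eq:fixed} and to \eqref{eq:W}. We find that
$(\Theta_zU(z),\Theta_zW(z))$ satisfies \eqref{eq:alg} with $(c,p)=(u(z),\nabla u(z))$. By
Proposition \ref{prop:alg} the second term equals $\mathfrak C^\eps(u(z),\nabla u(z))$.
\end{Dem}

\subsection{Convergence of the BPHZ models}\label{sec:bphz}

\begin{thm}\label{thm:model}
Assume (SG), and let $Z^\eps,\bar Z^\eps$ be built from two mollifiers $\rho,\bar\rho$. There
is $\kappa>0$ such that for every $T_0$ and $p<\infty$, uniformly in $0<\eps'\le\eps\le1$,
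\[
\E\|Z^\eps\|^p\lesssim1,\qquad\E\|Z^\eps;\bar Z^{\eps'}\|^p\lesssim\eps^{\kappa p}.
\]
\end{thm}

\subsubsection{Exponents and norms}
Choose $\theta\notin\mathbb Z+\alpha\mathbb Z$ with
$2-2\alpha<\theta<\theta_0\wedge(2-\alpha)$. Choose an open interval $J\ni\alpha$ with
$\kappa=\alpha_0-\sup J>0$. We take it so small that these inequalities hold on $J$, and that
neither $\nu\alpha'$ nor $\nu\alpha'+\theta$ is an integer for $\alpha'\in J$ and
$1\le\nu\le E+1$. In this section $\alpha$ varies in $J$. This changes the degrees but not the
realizations.

By \eqref{eq:degree}, a tree with $|\tau|+\theta\le0$ has $\nu(\tau)=1$ and
$\mathfrak d(\tau)=0$, so it is a chain of bare nodes that ends with a noise. Therefore
\begin{equation}\label{eq:alternative}
|\Xi|+\theta<0,\qquad\text{and}\qquad|\tau|+\theta>0\text{ unless $\tau$ is a noise or is planted.}
\end{equation}

We call \emph{admissible} the kernel labels $k^2P_k$, and the noise labels in which $\varrho$
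is $\rho^\eps$, $\bar\rho^\eps$ or $\eps^{-\kappa}(\rho^\eps-\bar\rho^{\eps'})$ for some
$\eps'\le\eps$. We use two translation invariant spaces $\cX$ of functions of $z$, namely
$L^\infty$ and the Morrey space $\cM$ with norm
\[
\|F\|_\cM=\sup_{z,\;R\le1}R^\theta\fint_{B_R(z)}|F| .
\]
Let $F$ be a random function of $z$ that depends on some of the following parameters: a scale
$r$, a shift $w$, an integer $n\ge0$, and an element $h$ of the unit ball of $\cH$. Let $b$ be
a positive function of these parameters. We write
\[
F\preceq b\quad\text{in }\cX
\]
if, for every compact set $\mathfrak K$ and every bounded range of $r$ and $w$, the supremum
over the parameters of $\|\one_{\mathfrak K}F\|_\cX/b$ has moments of all orders, bounded
uniformly over the admissible labels. When no space is named, $\cX=L^\infty$.

Let $\varphi_n$ be the test functions at scale $2^{-n}$ of Appendix \ref{sec:germs}. For an
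admissible $\varrho$,
\begin{equation}\label{eq:noise}
\varphi_n*\varrho*h\preceq2^{-n(\alpha-2+\theta)}\quad\text{in }\cM .
\end{equation}
Indeed \eqref{eq:CM} gives the bound $2^{-n(\alpha_0-2+\theta)}$ for $\rho^\eps$ and
$\bar\rho^{\eps'}$. This is enough for their difference when $2^{-n}\le\eps$. When
$2^{-n}>\eps$, the function $\varphi_n*(\rho^\eps-\bar\rho^{\eps'})$ is $O(\eps2^n)$ times a
test function at scale $2^{1-n}$, and $\eps2^n\le(\eps2^n)^\kappa$.

\subsubsection{Two derivatives with respect to the noise}
Replace $\xi$ by $\xi+sh$, keeping $\ell$ fixed. The derivative at $s=0$ of $\Pi_z[\xi+sh]$ is
$\partial_h\Pi_z$. Let $\Pi^s_z$ be the realization with centre $z$, for the same noise
$\xi+sh$, such that
\[
\Pi_z^s\I\sigma=K*\Pi^s_z\sigma-\mathsf T_z^{<|\sigma|+2}(K*\Pi_z\sigma)
-\mathsf T_z^{<|\sigma|+2+\theta}\big(K*(\Pi^s_z\sigma-\Pi_z\sigma)\big).
\]
It is polynomial in $s$ and $\Pi_z^0=\Pi_z$. Its derivative $\dot\Pi_z$ at $s=0$ satisfies
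\[
\dot\Pi_z\I\sigma=K*\dot\Pi_z\sigma-\mathsf T_z^{<|\sigma|+2+\theta}(K*\dot\Pi_z\sigma).
\]
Differentiate \eqref{eq:real} in $s$, at $y=z$. The derivative of the substitution raises
degrees by at least $\theta$. A nonzero term in the derivative of $\Pi^\times\tau(z)$ has a
differentiated factor of degree less than $-\theta$, and other factors of degree at most $0$.
Hence
\begin{equation}\label{eq:vanishdot}
\dot\Pi_z\tau(z)=0\quad\text{if }|\tau|+\theta>0 .
\end{equation}

By Lemma \ref{lem:real}, each of $\Pi_z^s$ and $\Pi_z[\xi+sh]$ is the composition of $\Pi^s_y$
with a substitution, which equals $\Gamma_{yz}$ at $s=0$. Call $\dot\Gamma_{yz}$ and
$\widetilde\Gamma_{yz}$ the derivatives of these substitutions. Then
\begin{equation}\label{eq:reexp}
\dot\Pi_z=\dot\Pi_y\Gamma_{yz}+\Pi_y\dot\Gamma_{yz},\qquad
\partial_h\Pi_z=\dot\Pi_y\Gamma_{yz}+\Pi_y\widetilde\Gamma_{yz}.
\end{equation}
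The map $\dot\Gamma$ vanishes on polynomials and noises, and
\begin{equation}\label{eq:leibniz}
\dot\Gamma(\tau\tau')=\dot\Gamma\tau\,\Gamma\tau'+\Gamma\tau\,\dot\Gamma\tau',\qquad
\dot\Gamma\I_\bn\sigma=\I_\bn\dot\Gamma\sigma+D^\bn\dot Q(\sigma).
\end{equation}
The same holds for $\widetilde\Gamma$, with polynomials $\widetilde Q$. From \eqref{eq:Q},
\begin{equation}\label{eq:threeQ}
\begin{aligned}
\Pi_yQ_{yz}(\sigma)&=\Pi_z\I\sigma-\Pi_y\I\Gamma_{yz}\sigma,\\
\Pi_y\dot Q_{yz}(\sigma)&=\dot\Pi_z\I\sigma-\dot\Pi_y\I\Gamma_{yz}\sigma-\Pi_y\I\dot\Gamma_{yz}\sigma,\\
\Pi_y\widetilde Q_{yz}(\sigma)&=\partial_h\Pi_z\I\sigma-\dot\Pi_y\I\Gamma_{yz}\sigma-\Pi_y\I\widetilde\Gamma_{yz}\sigma .
\end{aligned}
\end{equation}
By \eqref{eq:reexp} the convolutions cancel on the right hand sides, and the Taylor polynomials
remain. By induction, $\dot Q(\sigma)$ and $\widetilde Q(\sigma)$ have degree less than
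$|\sigma|+2+\theta$. So $\dot\Gamma\tau$ and $\widetilde\Gamma\tau$ are combinations of trees
with fewer edges than $\tau$ and of degree less than $|\tau|+\theta$.

\subsubsection{The induction}

\begin{prop}\label{prop:induction}
Let $\tau$ have admissible labels, degree less than $3$ and at most $E$ edges. For every
$\alpha\in J$,
\begin{equation}\label{eq:A}
[\Pi_z\tau]_{z,r}\preceq r^{|\tau|},\qquad|\Gamma_{z,z+w}\tau|_\beta\preceq\|w\|^{|\tau|-\beta}.
\end{equation}
If $|\tau|<0$, one also has
\begin{align}
[\dot\Pi_z\tau]_{z,r}&\preceq r^{|\tau|+\theta}\text{ in }\cM,&
|\dot\Gamma_{z,z+w}\tau|_\beta&\preceq\|w\|^{|\tau|+\theta-\beta}\text{ in }\cM,\label{eq:B}\\
[\partial_h\Pi_z\tau]_{z,r}&\preceq r^{|\tau|},&
\fint_{B_r(z)}|\widetilde\Gamma_{yz}\tau|_\beta\,dy&\preceq r^{|\tau|-\beta}.\label{eq:C}
\end{align}
\end{prop}

\begin{Dem}
There are finitely many shapes of such trees, and the claim is clear for polynomials. Assume it
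for all $\sigma\prec\tau$.

\emph{Step 1: the bounds on $\Gamma$, $\dot\Gamma$ and $\widetilde\Gamma$.} For
$\sigma\prec\tau$, Lemma \ref{lem:schauder} turns each of the first bounds in
\eqref{eq:A}--\eqref{eq:C} for $\sigma$ into the same bound for $\I\sigma$. Now let $\sigma$ be
a branch of $\tau$. If $|\tau|<0$, then $\sigma$ and all the trees of $\Gamma_{yz}\sigma$ have
negative degree. For a polynomial $Q=\sum Q_\bk X^\bk$ of bounded degree one has
$r^{|\bk|}|Q_\bk|\lesssim[\Pi_yQ]_{y,r}$. Test the first two lines of \eqref{eq:threeQ} at $y$,
on the scale $r=\|y-z\|$, and use $[F]_{y,r}\lesssim[F]_{z,2r}$. This gives
\begin{equation}\label{eq:Qbound}
Q_{z,z+w}(\sigma)_\bk\preceq\|w\|^{|\sigma|+2-|\bk|},\qquad
\dot Q_{z,z+w}(\sigma)_\bk\preceq\|w\|^{|\sigma|+2+\theta-|\bk|}\text{ in }\cM .
\end{equation}
Test the third line at $y$ on a scale $r$, and average over $y\in B_r(z)$. Since
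$\fint_{B_r(z)}|F|\lesssim r^{-\theta}\|F\|_\cM$, the gain $r^\theta$ in the term with
$\dot\Pi_y$ is exactly used up, and
\[
\fint_{B_r(z)}|\widetilde Q_{yz}(\sigma)_\bk|\,dy\preceq r^{|\sigma|+2-|\bk|}.
\]
The second bounds in \eqref{eq:A}--\eqref{eq:C} for $\tau$ follow from the multiplicativity of
$\Gamma$ and from \eqref{eq:leibniz}.

We also have
\[
\Pi_{z+w}\tau-\Pi_z\tau=\Pi_z(\Gamma_{z,z+w}\tau-\tau),\qquad
\dot\Pi_{z+w}\tau-\dot\Pi_z\tau=\dot\Pi_z(\Gamma_{z,z+w}\tau-\tau)+\Pi_z\dot\Gamma_{z,z+w}\tau,
\]
and only trees $\sigma\prec\tau$ appear on the right hand sides. So the hypothesis
\eqref{eq:coherent} of Lemma \ref{lem:germ} holds with $\beta_0=\alpha-2$ for the germ
$\Pi_z\tau$ in $L^\infty$, with $\beta=|\tau|$. If $|\tau|<0$ it also holds for $\dot\Pi_z\tau$
in $\cM$, with $\beta=|\tau|+\theta$. When $|\tau|>0$, parts (ii) and (iii) of that lemma and
\eqref{eq:vanish} complete the proof. From now on $|\tau|<0$.

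\emph{Step 2: the bound on $\dot\Pi_z\tau$.} By Lemma \ref{lem:germ} (iii) it suffices to show
that $(\dot\Pi_z\tau*\varphi_n)(z)\preceq2^{-n(|\tau|+\theta)}$ in $\cM$. If $\tau$ is a noise
this is \eqref{eq:noise}. If $\tau=\I_\bn\sigma$, move $\partial^\bn$ onto $\varphi_n$ and use
the bound on $\dot\Pi_z\I\sigma$ from Step 1. Otherwise $|\tau|+\theta>0$ by
\eqref{eq:alternative}, and we use \eqref{eq:vanishdot} and Lemma \ref{lem:germ} (ii).

\emph{Step 3: the bound on $\partial_h\Pi_z\tau$.} Averaging the second identity of
\eqref{eq:reexp} over $y$, we get
\[
[\partial_h\Pi_z\tau]_{z,r}\lesssim\fint_{B_r(z)}\Big([\dot\Pi_y\Gamma_{yz}\tau]_{y,2r}
+[\Pi_y\widetilde\Gamma_{yz}\tau]_{y,2r}\Big)dy\preceq r^{|\tau|}.
\]
The first term is bounded by Step 2 and the induction hypothesis. In the second one $\Pi_y$ only
acts on trees with fewer edges than $\tau$.

\emph{Step 4: the expectation.} Set $F_n(z)=(\Pi_z\tau*\varphi_n)(z)$. The construction of
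$\Pi_z$ commutes with translations, so $F_n$ is stationary. Lemma \ref{lem:germ} (i) then gives
$|\E F_n-\E F_{n+1}|\lesssim2^{-n|\tau|}$. To bound $\E F_0$, write $\bPi=\Pi_0\Gamma$. By
\eqref{eq:Q} the polynomials of $\Gamma$ satisfy
$\Pi_0Q(\sigma)=K*\Pi_0\Gamma\sigma-\Pi_0\I\Gamma\sigma$. Testing at scale one and climbing from
the leaves to the root, we see that the coefficients of $\Gamma\tau$ have uniformly bounded
moments. Since $\Pi_0\tau=\bPi\tau-\Pi_0(\Gamma\tau-\tau)$ and $\E\,\bPi\tau=0$, we get
$|\E F_0|\lesssim1$. As $|\tau|<0$, summing the increments gives $|\E F_n|\lesssim2^{-n|\tau|}$.

\emph{Step 5: the bound on $\Pi_z\tau$.} Applying \eqref{eq:SG} to $|F|^{p/2}$ gives the usual
inequality
\[
\|F\|_{L^p(\Omega)}\lesssim_p|\E F|+\Big\|\sup_{\|h\|_\cH\le1}|\partial_hF|\Big\|_{L^p(\Omega)} .
\]
The variable $F_n(z)$ is a continuous polynomial function of the smooth fields $\varrho*\xi_l$
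restricted to a compact set. Replacing each field by a Riemann sum for its convolution with a
narrow mollifier, we approximate $F_n(z)$ and its derivative by cylindrical functions, in every
$L^p(\Omega)$. So the inequality applies, and Steps 3 and 4 give
$\|F_n(z)\|_{L^p(\Omega)}\lesssim2^{-n|\tau|}$. With $\pi_n$ as in Appendix \ref{sec:germs},
H\"older's inequality gives
\[
\E\sup_{\mathfrak K}|\pi_n*F_{n+1}|^p\lesssim2^{n(d+2)}\,2^{-np|\tau|}.
\]
Take $p$ large, sum over $n$ and use Lemma \ref{lem:germ} (i). We obtain
$F_n\preceq2^{-n(|\tau|-\kappa')}$ for every $\kappa'>0$. This holds for every $\alpha$ in the open
interval $J$, and $|\tau|$ is strictly increasing in $\alpha$, so we may drop $\kappa'$. Lemma
\ref{lem:germ} (iii) concludes.
\end{Dem}

\begin{Dem}[ of Theorem \ref{thm:model}]
Let $\tau$ be a tree of the structure, with kernel labels $P_{k_e}$. By multilinearity, the
constant in the first bound of \eqref{eq:A} has $L^p(\Omega)$ norm $O(\prod_ek_e^{-2})$. The same
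holds for the constant in the first bound of \eqref{eq:Qbound}, the product running over the edges
of $\I\sigma$. These products are summable over the labels, so the suprema of these constants over
all trees have moments of all orders. Each $\Gamma_{yz}\tau$ is a sum of a bounded number of trees,
whose coefficients are products of powers of $y-z$ and of coefficients of the $Q_{yz}$. Since the
structure carries the $\ell^1$ norm, this bounds $\|Z^\eps\|$. To compare $Z^\eps$ with
$\bar Z^{\eps'}$, change the noise labels one at a time. Each difference is $\eps^\kappa$ times a
quantity with admissible labels, and the same argument applies.
\end{Dem}

\subsection{Convergence of the solutions}

\begin{Dem}[ of Theorem \ref{thm:local}]
For each integer $M$, compose $a,f,g$ with a smooth compactly supported map of $\R^N$ that is the
identity on the ball of radius $M+2$. Section \ref{sec:local} applies to these coefficients. By
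Proposition \ref{prop:alg} they give the same equation \eqref{eq:ren} as long as $|u^\eps|\le M+1$.
Theorem \ref{thm:fixed}, Proposition \ref{prop:equation} and Lemma \ref{lem:unique} show that the
maximal classical solution $u^\eps$ exists. By Theorem \ref{thm:model}, for each $M$ and $T_0$ the
models converge in probability to a limit that does not depend on the mollifier, and almost surely
along $\eps_j=2^{-j}$.

We use the following stability property. Suppose that a solution satisfies
$\sup_{t\le T}\|u(t)\|_{C^\eta}\le M$, and let $\bar u$ start from the same initial condition with
another model, both models having norm at most $M'$. If $\|Z;\bar Z\|$ is small enough in terms of
$M,M',T$, then $\bar u$ exists on $[0,T]$ and $\|u-\bar u\|_{\cC^\eta}\lesssim\|Z;\bar Z\|$. This
follows from finitely many applications of \eqref{eq:stab} with $A=M+1$.

Let $T_*$ be the supremum of the times $T$ such that
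$\limsup_j\sup_{t\le T}\|u^{\eps_j}(t)\|_{C^\eta}<\infty$. It is positive by \eqref{eq:bounds}. For
$T<T_*$, stability shows that $u^{\eps_j}$ is a Cauchy sequence in $\cC^\eta([0,T]\times\T^d)$. Call
$u$ its limit. Comparing $u^\eps$ with $u^{\eps_j}$ and letting $j\to\infty$, we see that $u^\eps$ is
close to $u$ as soon as its model is close to the limit model, whatever the mollifier. This is the
convergence in probability.

Suppose finally that $T_*<\infty$ and that $\|u(t_n)\|_{C^\eta}$ is bounded along a sequence
$t_n\uparrow T_*$. Since $u^{\eps_j}(t_n)\to u(t_n)$ in $C^\eta$, Theorem \ref{thm:fixed} bounds
$u^{\eps_j}$ for large $j$ on $[t_n,t_n+t_0]$, with $t_0>0$ independent of $n$. This contradicts the
definition of $T_*$.
\end{Dem}

\subsection{Examples satisfying Assumption (SG)}\label{sec:examples}

A centered Gaussian noise satisfies \eqref{eq:SG} with its Cameron--Martin space, so only
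\eqref{eq:CM} has to be checked.

\subsubsection{Space white noise}
Here $\cH=L^2(\T^d)$. The Cauchy--Schwarz and Young inequalities bound the left hand side of
\eqref{eq:CM} by a multiple of $(r\vee R)^{-d/2}\|h\|_\cH$. So $\alpha_0=2-d/2$ and $\theta_0=d/2$,
and (SG) holds for $d\in\{2,3\}$. For $d=2$ and $N=m=1$ the recursion \eqref{eq:alg} gives the
counterterm
\[
\ell^\eps_{a}\big(\Xi\,\I\Xi\big)\,f'f+\ell^\eps_{a}\big(\I_i\Xi\;\I_j\Xi\big)\,g^{ij}f^2
+\ell^\eps_{a}\big(\I\Xi\;\I_{ij}\Xi\big)\,(a^{ij})'f^2,
\]
which has the form found in \cite{BDH,GH}.

\subsubsection{Fractional spacetime noises}
Here $\cH$ is the parabolic Sobolev space $H^s(\R\times\T^d)$ with $s=\alpha_0-1+d/2$. If $s>0$, it
embeds in $L^q$ with $(d+2)/q=2-\alpha_0$. H\"older's inequality then gives \eqref{eq:CM} with
$\theta_0=2-\alpha_0$, which is larger than $2-2\alpha_0$. This covers all $d\ge2$. If $s\le0$ then
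$d=1$, and Plancherel's identity gives $\|h*\psi^r\|_{L^2}\lesssim r^s\|h\|_\cH$ and
$\|h*\psi^r\|_\infty\lesssim r^{s-3/2}\|h\|_\cH$. So $\theta_0=3/2$, and (SG) holds for
$\alpha_0>1/4$. The spacetime white noise is the case $s=0$.

\section{Global well-posedness}\label{sec:global}

We work under the hypotheses of Theorem \ref{thm:global} and take for $\Lambda_0$ the closure of the
range of $a$. We first recall a classical estimate for the equation without noise.

\begin{lem}\label{lem:KS}
For $M>0$ there are $\eta_1,K_0>0$ such that every classical solution of
$(\partial_t-a^{ij}(v)\partial_{ij})v=g^{ij}(v)\partial_iv\,\partial_jv$ started at time $s$ with
$\|v(s)\|_\infty\le M$ satisfies
\[
\|v(t)\|_\infty\le M,\qquad[v(t)]_\eta\le K_0(t-s)^{-\eta/2}\qquad(0<\eta\le\eta_1).
\]
\end{lem}

\begin{Dem}
Constants are solutions, so the first bound follows from Lemma \ref{lem:unique}. Let
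$\mathcal L=\partial_t-a^{ij}(v)\partial_{ij}$ and $\mathcal Q_r=(t-r^2,t]\times\{|x'-x|<r\}$, with
$16r^2<t-s$. We use the weak Harnack inequality of Krylov \& Safonov \cite{KS},
\cite[Chapter VII]{Lie}: if $w\ge0$ and $\mathcal Lw\ge0$ in $\mathcal Q_{4r}$, and $w\ge1$ on half of
$\mathcal Q_r-(4r^2,0)$, then $w\ge c_0$ on $\mathcal Q_r$, where $c_0>0$ depends only on $d$ and on the
ellipticity constants.

Choose $b>0$ with $|g^{ij}p_ip_j|\le b\,a^{ij}p_ip_j$ on $[-M,M]$. Let $v_-$ and $v_+$ be the infimum
and the supremum of $v$ on $\mathcal Q_{4r}$. The functions $1-e^{-b(v-v_-)}$ and $1-e^{-b(v_+-v)}$ are
nonnegative supersolutions. They are comparable to $v-v_-$ and $v_+-v$, with constants depending on $b$
and $M$. One of the two differences is at least $(v_+-v_-)/2$ on half of $\mathcal Q_r-(4r^2,0)$. So the
oscillation of $v$ on $\mathcal Q_r$ is at most $(1-c_1)(v_+-v_-)$, with $c_1>0$ depending only on $M$
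and the coefficients. Iterating, we get $|v(t,x)-v(t,x')|\le K_0(1\wedge|x-x'|/\sqrt{t-s})^{\eta_1}$.
\end{Dem}

\begin{Dem}[ of Theorem \ref{thm:global}]
Fix $T_0$ and $\eps$, and write $u$ for $u^\eps$. We show that $u$ exists on $[0,T_0]$ and satisfies
\eqref{eq:apriori}, with a constant that depends on $\eps$ and $u_0$ only through bounds on $\|Z^\eps\|$
and $\|u_0\|_\infty$. All time intervals below are cut at $T_0$.

\emph{Step 1: the sup norm.} This is the argument of \cite{ES}. Let $c_0\in\R$ and
$b=\langle c_0\rangle^\mu$. By \eqref{eq:growth} the coefficients \eqref{eq:affine} are bounded in
$C^{n_*}([-\frac12,\frac12])$, uniformly in $c_0$. Compose them with a fixed smooth map into
$[-\frac12,\frac12]$ that is the identity on $[-\frac13,\frac13]$, and apply Theorem \ref{thm:fixed} with
zero initial condition. We get $t_0>0$, independent of $c_0$ and of $s\le T_0$, such that the solution of
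\eqref{eq:ren} started from the constant $c_0$ at time $s$ exists on $[s,s+t_0]$ and stays within
$\langle c_0\rangle/4$ of $c_0$. By Lemma \ref{lem:unique}, $u$ lies between the two solutions started
from $\pm\|u(s)\|_\infty$. So $1+\|u\|_\infty$ grows at most by a factor $5/4$ on each interval of length
$t_0$, and
\[
\|u(t)\|_\infty\le M
\]
for some $M$, as long as $u$ exists in $[0,T_0]$. We may assume that $\|Z^\eps\|\le M$. We modify the
coefficients outside $[-M-1,M+1]$ so that they are in $C_b^\infty$, and we decrease $\eta$ so that
$\eta\le\eta_1$. Let $c$, $C\ge1$ and $T_A$ be given by Theorem \ref{thm:fixed}.

\emph{Step 2: a large H\"older seminorm decays.} We claim that there are $A_0,K_1,c'$ with the following
property. If $A\ge A_0$ and $[u(s)]_\eta\le A$, then $u$ exists up to the time $s'=s+c'A^{-2/\eta}$, and
\begin{equation}\label{eq:half}
\sup_{s\le t\le s'}[u(t)]_\eta\le2K_1A,\qquad[u(s')]_\eta\le A/2 .
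\end{equation}
Let $v$ solve the equation with $f=0$, started from $u(s)$. Its counterterm vanishes. We bound
$[v(t)]_\eta$ by \eqref{eq:bounds} for $t-s\le T_A$ and by Lemma \ref{lem:KS} afterwards. This gives
$[v(t)]_\eta\le K_1A$ with $K_1=C\vee K_0c^{-\eta/2}$, and in particular $v$ is global. Set $A'=2K_1A$.
Choose an integer $n$ with $2K_0K_1(nc)^{-\eta/2}\le1/4$; it does not depend on $A$. Set $s'=s+nT_{A'}$.
By Lemma \ref{lem:KS},
\[
[v(s')]_\eta\le K_0(nT_{A'})^{-\eta/2}\le A/4 .
\]
Let $e_j$ be the supremum of $\|u(t)-v(t)\|_{A'}$ over $[s,s+jT_{A'}]$, so that $e_0=0$. Suppose that
$e_j\le K_1A$. Then at the end of that interval both functions have sup norm at most $M$ and seminorm at
most $A'$. Theorem \ref{thm:fixed}, used with a single model and with $\bar f=0$, extends $u$ by one more
step and gives
\[
e_{j+1}\le C\big(e_j+\|f\|_{C_b^{n_*}}\big).
\]
No factor $A$ appears here, because the noise is subcritical. So $e_j\le K_2=nC^n\|f\|_{C_b^{n_*}}$ for
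all $j\le n$, provided $A\ge A_0=1\vee4K_2$. Since $K_2\le A/4$, we get \eqref{eq:half}.

\emph{Step 3: iteration.} Start at time $0$ with a value $A=2^jA_0\ge[u_0]_\eta$. Apply Step 2
successively with $A,A/2,\dots,A_0$, and then repeatedly with $A_0$. This extends $u$ to $[0,T_0]$. The
lengths of the first rounds increase geometrically, so during a round with parameter $A>A_0$ the elapsed
time satisfies $t\lesssim A^{-2/\eta}$. Hence $[u(t)]_\eta\le K_3t^{-\eta/2}$ on $(0,T_0]$, with $K_3$
independent of $[u_0]_\eta$.

Given $t\le T_0$, take $A=K_4t^{-\eta/2}$, with $K_4$ so large that $A\ge1$, $T_A\le t/2$ and
$[u(t')]_\eta\le A$ for $t'\in[t/2,t]$. The last bound of \eqref{eq:bounds}, used from the time $t-T_A$,
gives $[u(t)]_\alpha\lesssim t^{-\alpha/2}$.

This proves \eqref{eq:apriori} for $u^\eps$. Together with \eqref{eq:bounds} near $t=0$, it bounds
$\sup_{t\le T_0}\|u^\eps(t)\|_{C^\eta}$ for the original exponent $\eta$. The norms $\|Z^{\eps_j}\|$ are
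almost surely bounded in $j$, so $T_*\ge T_0$ and \eqref{eq:apriori} passes to the limit. Finally $T_0$ is
arbitrary and $\alpha$ can be taken as close to $\alpha_0$ as we wish.
\end{Dem}

\appendix
\section{Appendix}

\subsection{Two lemmas on germs}\label{sec:germs}

These are versions of the reconstruction theorem and of the Schauder estimate of \cite{Hai14}, with test
functions chosen as in \cite{HS}. The proofs only use the triangle inequality and translations by bounded
amounts. So they apply in both spaces $\cX$ and preserve the relation $\preceq$.

Fix an even nonnegative mollifier $\pi$ supported in $B_{1/2}(0)$. Set $\pi_n=\pi^{2^{-n}}$ and
$\varphi_n=\pi_n*\pi_{n+1}*\cdots$. Then $\varphi_0$ is a mollifier, $\varphi_n=\varphi_0^{2^{-n}}$ and
$\varphi_n=\pi_n*\varphi_{n+1}$. Below $G_z(y)$ is a random function, smooth in $(z,y)$.

\begin{lem}\label{lem:germ}
Let $-2<\beta_0\le\beta$ and $F_n(z)=(G_z*\varphi_n)(z)$. Suppose that
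\begin{equation}\label{eq:coherent}
[G_{z+w}-G_z]_{z,r}\preceq r^{\beta_0}(r+\|w\|)^{\beta-\beta_0}\quad\text{in }\cX .
\end{equation}
Then the following holds in $\cX$.
\begin{enumerate}
\item[(i)] $F_n-\pi_n*F_{n+1}\preceq2^{-n\beta}$.
\item[(ii)] If $\beta>0$ and $G_z(z)=0$ for all $z$, then $F_n\preceq2^{-n\beta}$.
\item[(iii)] If $F_n\preceq2^{-n\beta}$, then $[G_z]_{z,r}\preceq r^\beta$.
\end{enumerate}
\end{lem}

\begin{Dem}
Part (i) follows from \eqref{eq:coherent} and the identity
\[
(F_n-\pi_n*F_{n+1})(z)=\int\pi_n(w)\,\big((G_z-G_{z-w})*\varphi_{n+1}\big)(z-w)\,dw .
\]
In (ii), $F_j\to0$ locally uniformly. So $F_n$ is the sum over $j\ge n$ of the functions
$\pi_n*\dots*\pi_{j-1}*(F_j-\pi_j*F_{j+1})$, and we use (i). For (iii), let $n\ge0$ be the smallest
integer with $2^{-n}\le r$, and write
\[
G_z(\psi^r_z)=\int\psi_z^r\,(G_z*\varphi_n)+\sum_{j\ge n}\int(\psi^r_z-\pi_j*\psi_z^r)\,(G_z*\varphi_{j+1}).
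\]
As $\pi$ is even, $|\psi^r-\pi_j*\psi^r|\lesssim(2^{-j}/r)^2r^{-d-2}\one_{B_{2r}(0)}$ uniformly in
$\psi\in\mathscr B$. For $\|w\|\le2r$ and $j\ge n$, the hypothesis and \eqref{eq:coherent} give
$(G_z*\varphi_j)(z+w)\preceq2^{-j\beta_0}r^{\beta-\beta_0}$. The series converges because $\beta_0>-2$,
and its sum is of order $r^\beta$.
\end{Dem}

\begin{lem}\label{lem:schauder}
Let $\beta>-2$ not be an integer, and let $P$ range in a bounded subset of $\mathscr K$. If
$[G_z]_{z,r}\preceq r^\beta$ in $\cX$, then
$\big[K*G_z-\mathsf T_z^{<\beta+2}(K*G_z)\big]_{z,r}\preceq r^{\beta+2}$ in $\cX$.
\end{lem}

\begin{Dem}
We bound the contribution of each term of \eqref{eq:dyadic}. If $2^{-j}\le r$, we treat the convolution and
its Taylor polynomial separately, and get a multiple of
\[
2^{-2j}[G_z]_{z,2r}+\sum_{|\bk|<\beta+2}r^{|\bk|}\,2^{j(|\bk|-2)}[G_z]_{z,2^{-j}}.
\]
If $2^{-j}>r$, Taylor's formula \cite[Proposition A.1]{Hai14} gives a multiple of
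\[
\sum_{\beta+2<|\bk|<\beta+4}r^{|\bk|}\,2^{j(|\bk|-2)}[G_z]_{z,2^{1-j}}.
\]
After taking norms, both sums over $j$ are geometric and of order $r^{\beta+2}$.
\end{Dem}

\subsection{Uniqueness and comparison for classical solutions}

\begin{lem}\label{lem:unique}
Two classical solutions $u,\bar u$ of \eqref{eq:ren} with the same initial condition coincide. If $N=1$ and
$u\le\bar u$ initially, then $u\le\bar u$ as long as both exist.
\end{lem}

\begin{Dem}
Take $0$ as the initial time. The counterterm is smooth, and affine in the gradient. So for some small
$\kappa>0$ the difference $w=u-\bar u$ solves
\[
\big(\partial_t-a^{ij}(u)\partial_{ij}\big)w=b^i\partial_iw+b^0w,\qquad
|b^i|\lesssim t^{\kappa-1/2},\quad|b^0|\lesssim t^{\kappa-1}.
\]
If $N=1$, apply the maximum principle to $w\exp(-\int_0^t\|b^0(s)\|_\infty\,ds)$.

For general $N$, the operator on the left is parabolic with H\"older coefficients. Its Cauchy problem is
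uniquely solved by a fundamental solution that obeys Gaussian bounds, together with its gradient
\cite[Chapter 9]{Fri}, \cite{Eid}. If $w(0)=0$, the quantity
$\omega(t')=\sup_{t\le t'}t^{-\kappa}(|w|+t^{1/2}|\nabla w|)$ is finite, and the right hand side of the
equation is $O(\omega(t')\,t^{2\kappa-1})$ for $t\le t'$. Duhamel's formula gives
$\omega(t')\lesssim(t')^\kappa\omega(t')$, so $w=0$ for a short time. The same argument applies from any
time at which $w$ vanishes, and we conclude by continuity.
\end{Dem}

\end{document}
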